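\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Hm}{\bar H^-}
\newcommand{\Hp}{\bar H^+}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Homogenization Results for Nonconvex Hamilton-Jacobi Equations in Quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a coercive Hamilton-Jacobi equation must homogenize when its Hamiltonian is determined by the local pattern of a quasicrystal. Without convexity the answer is no. Homogenization fails for a smooth local potential on every Penrose tiling, and on the standard octagonal and icosahedral quasicrystals. In contrast, every coercive local Hamiltonian homogenizes on the canonical quasicrystals of codimension one in $\R^N$, except possibly for a set of slopes of Hausdorff dimension at most $N^2/(N+1)$. For self-similar quasicrystals in the plane we give a necessary and sufficient condition. The positive results use neither correctors nor subadditivity: they come from propagating maxima along the characteristics of a lower and an upper effective Hamiltonian.
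\end{abstract}

\noindent{\bf AMS Class. No}: 35B27, 35F21, 49L25, 52C23, 37B52.

\section{Introduction}

Let $\Lambda$ be a quasicrystal in $\R^N$, $N\geq2$, for instance a Penrose tiling of the plane. Let $H(y,p)$ be a Hamiltonian which is coercive in $p$ and {\it local}, meaning that $H(y,\cdot)$ depends only on what is seen of $\Lambda$ within a fixed distance of $y$. We study the limit, as $\e\to0$, of the viscosity solutions of
\begin{equation}\label{HJ}
u^\e_t+H\Big(\frac x\e,Du^\e\Big)=0\quad\hbox{in }\R^N\times(0,\infty),\qquad u^\e(\cdot,0)=u_0\,.
\end{equation}
No convexity in $p$ is assumed, so that \eqref{HJ} includes the Isaacs equations of differential games. The question is whether $u^\e$ converges to the solution of an equation
\begin{equation}\label{HJbar}
u_t+\bar H(Du)=0\quad\hbox{in }\R^N\times(0,\infty),\qquad u(\cdot,0)=u_0\,.
\end{equation}

This question falls between the two known theories. Homogenization holds for every coercive Hamiltonian which is periodic, by Lions, Papanicolaou \& Varadhan \cite{LPV} and Evans \cite{Ev}, or uniformly almost periodic, by Ishii \cite{Is}. Ishii's theorem does not apply here: two different translates of a Penrose tiling may agree on most of the plane, but they are not uniformly close unless the translation is small. In stationary ergodic media, homogenization holds for convex and quasiconvex Hamiltonians \cite{So,RT,AS} and in dimension one \cite{ATY,Ga}. Ziliotto \cite{Zi} showed that it fails in general. His example and its extensions \cite{FS,FFZ,Ji} use random media built for the purpose, with obstacles of unbounded size inserted scale by scale. The positive nonconvex results of \cite{AC,FS} assume a finite range of dependence, which quasicrystals do not have.

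We show that the answer depends on the quasicrystal. Say that $\Lambda$ has the {\it homogenization property} if \eqref{HJ} homogenizes for every coercive local Hamiltonian.

First, {\it no Penrose tiling has this property}. The same is true of all quadratic cut-and-project sets whose window is a polytope with two nonparallel rational facets (Theorem~\ref{thm:quad} and Corollary~\ref{cor:penrose}). The Hamiltonian has the form $H_0(p)-V(y)$, no subsequence homogenizes, and the failure persists with a small viscosity.

Second, {\it almost all quasicrystals of codimension one have it}, in every dimension (Theorem~\ref{thm:codim} and Proposition~\ref{pro:slopes}). For canonical tilings, such as the lozenge tilings given by discrete planes, this covers all slopes outside a set of Hausdorff dimension at most $N^2/(N+1)$, and all badly approximable slopes.

Third, {\it for self-similar quasicrystals in the plane we characterize the property} by a crossing condition on the hull (Theorem~\ref{thm:self}). Roughly speaking, Ziliotto's mechanism is the only obstruction. The condition always holds if the expansion turns the plane by an angle incommensurable with $\pi$.

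For the positive results we attach two continuous functions $\Hm$ and $\Hp$ to any coercive Hamiltonian. Limits of $u^\e$ are subsolutions for $\Hm$ and supersolutions for $\Hp$. If there is a gap between the two, we find a ray along which a subsolution is almost maximal and another along which a supersolution is almost minimal. By comparison, no large patch of $\Lambda$ occurs near both rays. What remains is a question about the geometry of $\Lambda$.

Among related works, variational problems in quasicrystals were homogenized by Braides, Riey \& Solci \cite{BRS} and by Ferreira, Fonseca \& Venkatraman \cite{FFV}. Weak KAM solutions on one-dimensional quasicrystals are studied in \cite{GPT}. We know of no earlier result, positive or negative, for general nonconvex local Hamiltonians in an aperiodic quasicrystal of dimension $N\geq2$. In the counterexample, the use of long flat obstacles in two directions is due to \cite{Zi}, and the barriers are of the kind used in \cite{FS,FFZ}. The new point is that such obstacles already exist in a Penrose tiling, at all scales, and can be recognized by a rule of bounded range.

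Section~\ref{sec:def} contains the definitions and assumptions. Section~\ref{sec:eff} introduces $\Hm$ and $\Hp$ and constructs the two rays. Sections~\ref{sec:codim} and \ref{sec:self} treat quasicrystals of codimension one and self-similar quasicrystals. The Penrose counterexample is in Section~\ref{sec:penrose}, and the barriers used for the negative results are in the appendix.

\section{Patterns and local Hamiltonians}\label{sec:def}

We write $B_r(x)$ for the open ball and $B_r=B_r(0)$. A {\it pattern} is a uniformly discrete, relatively dense set $\Lambda\subset\R^N$ whose points carry finitely many colours. A tiling with finitely many tiles up to translation is viewed as a pattern by marking a point in each tile and colouring it by the type of the tile. We write
$$y\sim_r y'\quad\hbox{if $\Lambda-y$ and $\Lambda-y'$ coincide in $B_r$, colours included.}$$
A pattern $\Lambda'$ is {\it locally derivable} from $\Lambda$ if there is $r_0$ such that, for all $r>0$, the relation $y\sim_{r+r_0}y'$ for $\Lambda$ implies $y\sim_ry'$ for $\Lambda'$. See \cite{BG} for background.

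The assumptions on $H:\R^N\times\R^N\to\R$ are the following.
\begin{itemize}
\item[{[H0]}] $H$ is bounded and uniformly continuous on $\R^N\times B_R$ for every $R$.
\item[{[H1]}] $\inf_yH(y,p)\to+\infty$ as $|p|\to\infty$.
\item[{[H2]}] There is $r_0>0$ such that $H(y,\cdot)=H(y',\cdot)$ whenever $y\sim_{r_0}y'$.
\end{itemize}
Functions with property [H2] will be called {\it local}. They are the pattern-equivariant functions of \cite{Ke}.

\begin{defi}
The Hamiltonian $H$ \emph{homogenizes} if there is a continuous function $\bar H$ such that, for every bounded uniformly continuous $u_0$, the solution of \eqref{HJ} converges locally uniformly to the solution of \eqref{HJbar}. The pattern $\Lambda$ has the \emph{homogenization property} if every $H$ satisfying {\rm[H0]--[H2]} homogenizes.
\end{defi}

All differential inequalities are in the viscosity sense. A {\it subsolution of level $\mu$} is a continuous function with $H(y,Dv)\leq\mu$, and supersolutions of level $\mu$ are defined likewise. We use three standard facts; see \cite{Ba}.
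\begin{itemize}
\item[(F1)] If $H(y,p)>\mu$ whenever $|p|\geq K$, then a subsolution of level $\mu$ in a ball is $K$-Lipschitz.
\item[(F2)] Let $\varpi$ be a modulus of continuity of $H$ on $\R^N\times\overline B_{K+1}$. If $v$ is a $K$-Lipschitz subsolution of level $\mu$, and $\phi\in C^1$ satisfies $|D\phi|\leq\delta\leq1$, then $v+\phi$ is a subsolution of level $\mu+\varpi(\delta)$. The same holds for supersolutions, with level $\mu-\varpi(\delta)$.
\item[(F3)] If $v$ and $v'$ are a Lipschitz subsolution and a Lipschitz supersolution in a ball, of levels $\mu<\mu'$, then $v-v'$ attains its maximum on the boundary.
\end{itemize}

\section{The lower and upper effective Hamiltonians}\label{sec:eff}

\subsection{Definition and first properties}

\begin{defi}
A \emph{$(q,\mu,r)$-peak} centred at $x$ is a function $v\in C(\overline B_r(x))$ which is a subsolution of level $\mu$ in $B_r(x)$ and for which $v(y)-q\cdot y$ is maximal at $y=x$. A \emph{$(q,\mu,r)$-pit} is defined in the same way, with a supersolution and a minimum. We set
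$$\Hm_r(q):=\inf\{\mu:\hbox{a $(q,\mu,r)$-peak exists}\},\qquad \Hp_r(q):=\sup\{\mu:\hbox{a $(q,\mu,r)$-pit exists}\},$$
where the centre is arbitrary, and $\Hm:=\sup_r\Hm_r$, $\Hp:=\inf_r\Hp_r$.
\end{defi}

By restriction to smaller balls, $\Hm_r$ is nondecreasing and $\Hp_r$ is nonincreasing in $r$.

\begin{lem}\label{lem:basic}
Assume {\rm[H0]} and {\rm[H1]}.

\noindent(i) For every $R$ there is $K\geq R$ such that a peak or a pit with $|q|,|\mu|\leq R$ can be replaced by a $K$-Lipschitz one with the same centre and parameters.

\noindent(ii) The functions $\bar H^\pm$ are continuous, and $\inf_yH(y,q)\leq\bar H^\pm(q)\leq\sup_yH(y,q)$.
\end{lem}

\noindent{\bf Proof.} (i) Choose $K\geq R$ with $H(y,p)>R$ for $|p|\geq K$. Peaks are $K$-Lipschitz by (F1). Given a pit $v$, set
$$\tilde v(y):=\min_{z\in\overline B_r(x)}\{v(z)+K|y-z|\}.$$
This function is $K$-Lipschitz. Since $K\geq|q|$, the function $\tilde v-q\cdot y$ is minimal at $x$. Suppose that $\tilde v-\phi$ has a local minimum at $y\in B_r(x)$, and let $z$ be a minimizer for $\tilde v(y)$. If $z=y$, then $v-\phi$ has a local minimum at $y$. If $z\neq y$, then $|D\phi(y)|=K$. In both cases $H(y,D\phi(y))\geq\mu$.

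(ii) The function $q\cdot y$ is a peak of level $\sup_yH(y,q)$ and a pit of level $\inf_yH(y,q)$. It is also a test function at the centre of any peak or pit of slope $q$. This gives the bounds for $\bar H_r^\pm$. By (i) and (F2), adding $(q'-q)\cdot y$ to a peak or a pit changes its slope to $q'$ and its level by at most $\varpi(|q-q'|)$. The $\bar H_r^\pm$ are therefore locally equicontinuous, and (ii) follows. \hfill$\Box$

\subsection{The convergence result}

The next lemma takes the place of the perturbed test function argument of \cite{Ev}.

\begin{lem}\label{lem:limit}
Assume {\rm[H0]} and {\rm[H1]}. Let $\e_k\to0$ and $y_k\in\R^N$. Let $u_k$ be equi-Lipschitz subsolutions of $u_t+H(y_k+x/\e_k,Du)=0$ in an open set, converging locally uniformly to $u$. Then $u_t+\Hm(Du)\leq0$. If the $u_k$ are supersolutions instead, then $u_t+\Hp(Du)\geq0$.
\end{lem}

\noindent{\bf Proof.} We treat subsolutions; the other case is symmetric. Let $\phi$ be smooth, and let $u-\phi$ have a local maximum, say at $(0,0)$. Put $q=D\phi(0,0)$ and $\mu=-\phi_t(0,0)$. There is $C>0$ such that, for all small $\delta$, the function $u-q\cdot x+\mu t-C|x|^2-Ct^2$ has a strict maximum at the origin on $\{|x|\leq\delta,\ |t|\leq\delta\}$. Set
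$$v_k(x):=\max_{|t|\leq\delta}\{u_k(x,t)+\mu t-Ct^2\}.$$
By strictness, there is $\delta'\in(0,\delta)$ such that, for $|x|\leq\delta'$ and $k$ large, this maximum is attained only where $|t|<\delta$. Hence $H(y_k+x/\e_k,Dv_k)\leq\mu+2C\delta$ in $B_{\delta'}$.

The maximum points of $v_k-C|x|^2-q\cdot x$ on $\overline B_{\delta'}$ tend to $0$. By (F2), in the variable $y=y_k+x/\e_k$, the function $(v_k-C|x|^2)/\e_k$ thus gives a peak of slope $q$, level $\mu+2C\delta+\varpi(2C\delta)$ and radius $\delta'/(2\e_k)$. Letting $k\to\infty$ and then $\delta\to0$, we get $\Hm(q)\leq\mu$. \hfill$\Box$

\begin{theo}\label{thm:conv}
Assume {\rm[H0]} and {\rm[H1]}. If $\Hp\leq\Hm$ in $\R^N$, then $H$ homogenizes, with $\bar H=\Hm$.
\end{theo}

\noindent{\bf Proof.} If $u_0$ is bounded and Lipschitz, then the $u^\e$ are equi-Lipschitz by coercivity. By Lemma~\ref{lem:limit}, every subsequential limit solves \eqref{HJbar} with $\bar H=\Hm$, and this solution is unique. General data follow by approximation, since both equations are contractions in the uniform norm. \hfill$\Box$

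\subsection{A geometric consequence of non-homogenization}

Both positive results rest on the following theorem. Its conclusion involves only the pattern.

\begin{theo}\label{thm:rays}
Assume {\rm[H0]--[H2]} and suppose that $H$ does not homogenize. Then there is $\rho>0$ such that, for every unit vector $\xi$, there are $b,b'\in\R^N$ with $\xi\in\R b+\R b'$ and the following property.

For every sequence $r_k\to\infty$ there are points $x_k,x_k'$ such that, for any $R,T>0$ and all large $k$,
\begin{equation}\label{rays}
x_k-r_k(tb+z)\ \not\sim_{Rr_k}\ x_k'-r_k(t'b'+z')\qquad\hbox{whenever } t,t'\in[0,T],\ \ |z|,|z'|\leq\rho R\,.
\end{equation}
\end{theo}

\noindent{\bf Proof.} By Theorem~\ref{thm:conv} there are $q_0$ and $a\in(0,1]$ with $\Hp(q_0)-\Hm(q_0)\geq2a$. The vectors $b$ and $b'$ will be a subgradient of $\Hm$ and a supergradient of $\Hp$, at two nearby points where a gap remains.

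\medskip
\noindent{\bf Step 1: choice of the slopes.} Since $\Hm$ is coercive, there is $f\in C^1(\R)$ with $f'\geq1$ and $f(s)=s$ for $s\leq\Hm(q_0)$, growing so fast that
$$f(\Hm(q))-|q|-\max_{|q'-q|\leq1}\Hp(q')\to+\infty\qquad\hbox{as }|q|\to\infty.$$
For $n\geq1$ and $\sigma\in(0,1]$, let $(q,q')$ maximize
$$\Hp(q')-f(\Hm(q))-n|q-q'|^2+\sigma\,\xi\cdot(q-q_0)\qquad\hbox{over }\{|q-q'|\leq1\}.$$
The maximum is at least $2a$. Therefore $q,q'\in B_{R_0}(q_0)$ and $n|q-q'|^2\leq C$, with $R_0\geq1$ and $C$ independent of $n$, $\sigma$ and $\xi$. Take $\sigma=a/R_0$. Since $f(s)\geq s$, we have
\begin{equation}\label{gap}
\Hp(q')-\Hm(q)\geq a\,.
\end{equation}

Let $K$ be given by Lemma~\ref{lem:basic}(i) for slopes in $B_{R_0}(q_0)$ and levels within $1$ of the values of $\bar H^\pm$ on this ball. Fix $\theta\in(0,1/6)$ with $\varpi(6\theta)<a$, put $\rho:=\theta/(8K)$, and take $n$ so large that $|q-q'|\leq\theta/4$. The constraint is then inactive. Set
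$$b':=2n(q'-q),\qquad b:=\frac{b'+\sigma\xi}{f'(\Hm(q))}\,.$$
Clearly $\xi\in\R b+\R b'$. Varying $q$ and $q'$ separately, and using that $f^{-1}$ is increasing and $C^1$, we obtain
\begin{equation}\label{subgrad}
\Hm(q+h)\geq\Hm(q)+b\cdot h+o(|h|),\qquad \Hp(q'+h)\leq\Hp(q')+b'\cdot h+o(|h|).
\end{equation}

\medskip
\noindent{\bf Step 2: the extrema propagate along rays.} By the definition of $\bar H^\pm$, there are a $(q,\Hm(q)+1/k,kr_k)$-peak $v_k$ and a $(q',\Hp(q')-1/k,kr_k)$-pit $v_k'$, both $K$-Lipschitz. Let $x_k$ and $x_k'$ be their centres. For $|y|\leq k$ put
$$W_k(y):=\frac{v_k(x_k+r_ky)-v_k(x_k)}{r_k}-q\cdot y,\qquad W_k'(y):=\frac{v_k'(x_k'+r_ky)-v_k'(x_k')}{r_k}-q'\cdot y.$$
These functions are $2K$-Lipschitz and vanish at $0$, and $W_k\leq0\leq W_k'$. We claim that
\begin{equation}\label{ridge}
W_k(-tb)\to0\quad\hbox{and}\quad W_k'(-tb')\to0,\qquad\hbox{locally uniformly in }t\geq0.
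\end{equation}
The argument is the classical one for the propagation of maxima \cite{Bo,BD}.

Let $W$ be a subsequential limit of $W_k$. Lemma~\ref{lem:limit}, applied to $q\cdot y+W_k(y)-(\Hm(q)+1/k)t$, gives
\begin{equation}\label{Weq}
\Hm(q+DW)\leq\Hm(q)\quad\hbox{in }\R^N.
\end{equation}
Let $Z=\{W=0\}$ and $d(t)=\dist(-tb,Z)^2$, so that $d(0)=0$. Fix $t\geq0$, choose a point $z\in Z$ nearest to $-tb$, and put $\psi(y)=|y+tb|^2+|y-z|^2$. Then $z$ is the only minimum point of $\psi$ on $Z$.

For $\delta>0$, let $z_\delta$ maximize $W-\delta\psi$. From $\delta\psi(z_\delta)-W(z_\delta)\leq\delta\psi(z)$ and $W\leq0$, we get $\psi(z_\delta)\leq\psi(z)$ and $W(z_\delta)\to0$ as $\delta\to0$. Hence $z_\delta\to z$. By \eqref{Weq} we have $\Hm(q+\delta D\psi(z_\delta))\leq\Hm(q)$. With \eqref{subgrad}, this gives in the limit $b\cdot(z+tb)\leq0$. Therefore, for all $h>0$,
$$d(t+h)\leq|z+tb+hb|^2\leq d(t)+h^2|b|^2.$$
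Summing over a subdivision of $[0,t]$ into $j$ equal parts gives $d(t)\leq t^2|b|^2/j$ for every $j$. So $W(-tb)=0$, which proves the first half of \eqref{ridge}.

For a limit $W'$ of $W_k'$ we minimize $W'+\delta\psi$, with $b'$ in place of $b$. This gives $\Hp(q'-\delta D\psi(z_\delta))\geq\Hp(q')$, hence $b'\cdot(z+tb')\leq0$, and we conclude in the same way.

\medskip
\noindent{\bf Step 3: comparison.} Suppose that \eqref{rays} fails for arbitrarily large $k$, and call $x$ and $x'$ the two points which appear there. Put $r=Rr_k/2$. Once $r\geq r_0$, assumption [H2] gives $H(x+y,\cdot)=H(x'+y,\cdot)$ for $|y|\leq r$. Note that $2K\rho Rr_k=\theta r/2$. By \eqref{ridge} and the signs of $W_k$ and $W_k'$, we have for $|y|\leq r$
\begin{align*}
v_k(x+y)-v_k(x)-q\cdot y&\leq\big(\theta/2+o(1)\big)r,\\
v_k'(x'+y)-v_k'(x')-q\cdot y&\geq-\big(\theta/2+|q-q'|+o(1)\big)r.
\end{align*}
For large $k$, the function
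$$y\mapsto\big(v_k(x+y)-3\theta|y|^2/r\big)-v_k'(x'+y)$$
is therefore strictly smaller on $\partial B_r$ than at $0$. Its first term is a subsolution of level $\Hm(q)+1/k+\varpi(6\theta)$. Its second term is a supersolution of level $\Hp(q')-1/k$ for the same Hamiltonian. By \eqref{gap}, the first level is less than the second when $k$ is large. This contradicts (F3). \hfill$\Box$

\section{The homogenization result in codimension one}\label{sec:codim}

\subsection{The patterns and the condition on the slope}

Let $\Gamma$ be a lattice of $\R^N\times\R$. We write its elements as $(\gamma,\gamma^*)$ and assume that the group $\Gamma^*$ of second components is dense in $\R$. Given $\beta_0<\dots<\beta_m$, we assume that the first projection is one-to-one on $\Gamma\cap(\R^N\times[\beta_0,\beta_m))$ and set
\begin{equation}\label{cps}
\Lambda:=\{\gamma:\ (\gamma,\gamma^*)\in\Gamma,\ \beta_0\leq\gamma^*<\beta_m\},
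\end{equation}
where $\gamma$ has colour $j$ if $\gamma^*\in[\beta_{j-1},\beta_j)$. The case where all $\beta_i-\beta_j$ lie in $\Gamma^*$ contains the canonical tilings of $\R^N$ by $N+1$ parallelotopes, which are the projections of discrete hyperplanes.

Let $g_r(y,s):=(y/r,r^Ns)$. We use one Diophantine assumption.
\begin{itemize}
\item[{[D]}] For some sequence $r_k\to\infty$, the lattices $g_{r_k}\Gamma$ converge to a lattice $\Gamma_\infty$ with no nonzero vector in $\R^N\times\{0\}$.
\end{itemize}
In suitable integer coordinates $(n,n_0)\in\Z^N\times\Z$ on $\Gamma$ we have $\gamma^*=\kappa(n_0+\alpha\cdot n)$ with $\kappa\neq0$. We call $\alpha\in\R^N$ the {\it slope}.

\begin{pro}\label{pro:slopes}
Assumption {\rm[D]} depends only on $\alpha$. It holds outside a set of Hausdorff dimension at most $N^2/(N+1)$, and it holds for every badly approximable $\alpha$.
\end{pro}

\noindent{\bf Proof.} Let $\Gamma_\alpha=\{(n,n_0+\alpha\cdot n)\}$. Then $\Gamma=P\Gamma_\alpha$ for an invertible linear map $P(y,s)=(Ay+sw,\kappa s)$. As $r\to\infty$, the maps $g_rPg_r^{-1}$ converge to $(y,s)\mapsto(Ay,\kappa s)$. So we may assume $\Gamma=\Gamma_\alpha$.

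Let $\nu_J$ be the average of the Dirac masses at $g_e^j\Gamma_\alpha$, $1\leq j\leq J$, in the space of unimodular lattices. By Kadyrov, Kleinbock, Lindenstrauss \& Margulis \cite[Theorem 1.1]{KKLM}, the set of $\alpha$ such that $\nu_J(Q)\to0$ for every compact set $Q$ has Hausdorff dimension at most $N-N/(N+1)$. This set contains no badly approximable slope, because such slopes have bounded orbits by Dani's correspondence.

For any other $\alpha$, the $\nu_J$ have a nonzero vague limit point. It is a finite $g_e$-invariant measure, supported on accumulation points of the orbit. By Poincar\'e's theorem, one of these points, $\Gamma_\infty$, is recurrent. A nonzero vector of $\Gamma_\infty$ in $\R^N\times\{0\}$ would be contracted to $0$ by the $g_e^j$, which is incompatible with recurrence. \hfill$\Box$

\subsection{The convergence result}

\begin{theo}\label{thm:codim}
Assume {\rm[D]}. The pattern \eqref{cps} has the homogenization property if all $\beta_i-\beta_j$ lie in $\Gamma^*$. It also has this property for almost every choice of $(\beta_0,\dots,\beta_m)$.
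\end{theo}

\noindent{\bf Proof.} We show that, at the scales $r_k$, every patch occurs near every long segment of a given direction. The description of patches by intervals of values of $\gamma^*$ is standard; see for instance \cite{HKW}.

\medskip
\noindent{\bf Step 1: a lower bound on these intervals.} Let $\delta(r)$ be the smallest nonzero value of $|\beta_i-\beta_j+\gamma^*|$, for $0\leq i,j\leq m$ and $(\gamma,\gamma^*)\in\Gamma$ with $|\gamma|\leq r$. We claim that, in both cases of the theorem,
\begin{equation}\label{gaps}
\limsup_{k\to\infty}\ r_k^N\delta(Rr_k)>0\qquad\hbox{for every integer }R\geq1.
\end{equation}
A term with $\beta_i-\beta_j\in\Gamma^*$ equals $|\eta^*|$ for a nonzero $(\eta,\eta^*)\in\Gamma$ with $|\eta|\leq Rr_k+C$. If $r_k^N|\eta^*|$ tended to $0$ along a subsequence, then the vectors $g_{r_k}(\eta,\eta^*)$ would accumulate at a nonzero vector of $\Gamma_\infty\cap(\R^N\times\{0\})$. Such terms are therefore bounded below by a positive multiple of $r_k^{-N}$. This settles the first case, and the terms $i=j$ in general.

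Now let $\beta=(\beta_0,\dots,\beta_m)$ range over a bounded set, and let $c\in(0,1)$. Only $O(r_k^N)$ lattice points can give a term smaller than $1$. So the set of $\beta$ for which some term with $i\neq j$ is smaller than $cr_k^{-N}$ has measure $O(c)$, uniformly in $k$. If \eqref{gaps} fails for a given $R$, then $\beta$ lies in this set for all large $k$. By Fatou's lemma, and since $c$ is arbitrary, such $\beta$ form a null set.

Next fix $x\in\R^N$ and a large $r$. Distinct numbers of the form $\beta_i-\gamma^*$ with $\gamma\in B_r(x)$ are at least $\delta(2r)$ apart. Hence there is an interval $I\ni0$ of length $\delta(2r)$ such that, for these $\gamma$, the truth of each inequality $\gamma^*+s\geq\beta_i$ does not depend on $s\in I$. For $(\eta,\eta^*)\in\Gamma$, the pattern $\Lambda-\eta$ is obtained by replacing $\gamma^*$ by $\gamma^*+\eta^*$ in \eqref{cps}. Thus
\begin{equation}\label{accept}
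\eta^*\in I\quad\Longrightarrow\quad x+\eta\sim_r x\,.
\end{equation}

\medskip
\noindent{\bf Step 2: long tubes contain lattice points.} Suppose that some $H$ satisfying [H0]--[H2] does not homogenize. Apply Theorem~\ref{thm:rays} with any $\xi$ and with the sequence $r_k$ of [D]. One of $b,b'$ is nonzero, and by the symmetry of \eqref{rays} we may assume $b\neq0$.

The closure of $\{(tb,0):t\geq0\}+\Gamma_\infty$ is $E+\Gamma_\infty$, where $E\neq\{0\}$ is a subspace spanned by vectors of $\Gamma_\infty$. By [D] we have $E\not\subset\R^N\times\{0\}$, so these two subspaces span $\R^{N+1}$. Since $\Gamma_\infty$ has a bounded fundamental domain, there is $C_0$ with
$$E+\Gamma_\infty+(B_{C_0}\times\{0\})=\R^{N+1}.$$
Choose an integer $R$ with $\rho R\geq C_0+1$. By \eqref{gaps}, choose $c>0$ such that $\delta(2Rr_k)\geq2cr_k^{-N}$ for infinitely many $k$. The open sets
$$U_T:=\{(tb+z,s):\ 0\leq t\leq T,\ |z|<C_0+1,\ |s|<c\}$$
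increase with $T$, and their union covers the torus $\R^{N+1}/\Gamma_\infty$. By compactness, a compact subset of one $U_T$ already covers it. Since $g_{r_k}\Gamma$ is the image of $\Gamma_\infty$ under linear maps tending to the identity, we get
\begin{equation}\label{tube}
U_T+g_{r_k}\Gamma=\R^{N+1}\qquad\hbox{for all large }k.
\end{equation}

\medskip
\noindent{\bf Step 3: conclusion.} Take a large $k$ with $\delta(2Rr_k)\geq2cr_k^{-N}$. Let $I$ be the interval of Step 1 for $x=x_k'$ and $r=Rr_k$, and let $s_0$ be its midpoint. Apply \eqref{tube} to the point $g_{r_k}(x_k-x_k',s_0)$. We find $(\eta,\eta^*)\in\Gamma$, $t\in[0,T]$ and $|z|\leq\rho R$ such that
$$x_k'+\eta=x_k-r_k(tb+z),\qquad|\eta^*-s_0|<cr_k^{-N}.$$
Then $\eta^*\in I$, and \eqref{accept} contradicts \eqref{rays} with $t'=0$ and $z'=0$. \hfill$\Box$

\section{The homogenization result for self-similar quasicrystals}\label{sec:self}

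In this section $N=2$. The {\it hull} $X$ is the closure of the set of translates of $\Lambda$, two patterns being close if they coincide in a large ball after a small translation. We make three assumptions.
\begin{itemize}
\item[{[S0]}] $\Lambda$ is repetitive: for every $r$ there is $R$ such that, for every $y$, each ball of radius $R$ contains a point $y'\sim_ry$. Then $X$ is compact and every orbit is dense.
\item[{[S1]}] $\Lambda$ is locally derivable from $\Phi\Lambda$, where $\Phi=\lambda O$ with $\lambda>1$ and $O$ orthogonal.
\item[{[S2]}] $X$ is almost automorphic. That is, there are a compact metrizable abelian group $\T$, a continuous homomorphism $\iota:\R^2\to\T$ with dense range, and a continuous map $\pi:X\to\T$ with $\pi(\omega+y)=\pi(\omega)+\iota(y)$, such that some fibre of $\pi$ is a single point.
\end{itemize}
A repetitive self-similar tiling of finite local complexity satisfies [S0] and [S1]. It satisfies [S2] if it has pure point spectrum; see \cite{ABKL}.

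\begin{theo}\label{thm:self}
Assume {\rm[S0]--[S2]}. Then $\Lambda$ has the homogenization property if and only if the following crossing condition holds.
\begin{itemize}
\item[{\rm[C]}] If $e,e'$ are linearly independent, and $Y,Y'\subset X$ are nonempty closed sets invariant under translation by $\R e$ and $\R e'$ respectively, then $Y\cap Y'\neq\emptyset$.
\end{itemize}
Both properties hold if no power $\Phi^k$, $k\geq1$, is a multiple of the identity.
\end{theo}

\noindent{\bf Proof.} Let $r_0$ be the radius in [S1], and put $\bar r=r_0/(\lambda-1)$. Then $y\sim_{r+\bar r}y'$ implies $\Phi y\sim_{\lambda r+\bar r}\Phi y'$. By induction,
\begin{equation}\label{scale}
y\sim_{1+\bar r}y'\quad\Longrightarrow\quad\Phi^jy\sim_{\lambda^j}\Phi^jy'\qquad(j\geq0).
\end{equation}
Replacing $\Phi$ by a power, we may assume that $O$ is the identity or a rotation of infinite order.

\medskip
\noindent{\bf Step 1: resonant directions.} Call $e\neq0$ {\it resonant} if $\iota(\R e)$ is not dense in $\T$. In that case some nontrivial character $\chi$ of $\T$ equals $1$ on $\iota(\R e)$. There are countably many characters, and each $\chi\circ\iota$ is a nontrivial character of $\R^2$. So there are only countably many resonant directions.

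Let $e\neq0$ be nonresonant, and let $Y$ be a nonempty closed set invariant under $\R e$. Then $\pi(Y)=\T$, so $Y$ contains all the one-point fibres. These contain a full orbit, which is dense. Hence $Y=X$.

\medskip
\noindent{\bf Step 2: the sufficient conditions.} Suppose that some $H$ satisfying [H0]--[H2] does not homogenize. Take a nonresonant $\xi$, and let $\rho,b,b'$ be given by Theorem~\ref{thm:rays}. Let $j_k\to\infty$ be any sequence such that $O^{j_k}$ converges, say to $O_\infty$. Let $x_k,x_k'$ correspond to $r_k=\lambda^{j_k}$. Put $y_k=\Phi^{-j_k}x_k$ and $y_k'=\Phi^{-j_k}x_k'$, and set $e=O_\infty^{-1}b$, $e'=O_\infty^{-1}b'$. Along a subsequence, $\Lambda-y_k\to\omega$ and $\Lambda-y_k'\to\omega'$ in $X$.

We claim that the half-orbits $\{\omega+te\}_{t\geq0}$ and $\{\omega'+t'e'\}_{t'\geq0}$ have disjoint closures. Otherwise they both enter an arbitrarily small neighbourhood of one point. Then there are $t,t'\geq0$ and, for large $k$, vectors $z_k$ with $|z_k|\leq\rho$ such that
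$$y_k-O^{-j_k}(tb+z_k)\ \sim_{1+\bar r}\ y_k'-t'O^{-j_k}b'.$$
Applying $\Phi^{j_k}$ and using \eqref{scale}, we contradict \eqref{rays} with $R=1$.

The limit sets $Y,Y'$ of the two half-orbits are thus disjoint. They are nonempty, closed, and invariant under $\R e$ and $\R e'$ respectively. By Step 1, each of $e,e'$ is zero or resonant.

If $O$ has infinite order, then $O_\infty$ can be any rotation. Since one of $b,b'$ is nonzero, we can make $e$ or $e'$ nonzero and nonresonant, a contradiction. So $\Lambda$ has the homogenization property in this case.

If $O$ is the identity, then the nonresonant vector $\xi$ lies in $\R e+\R e'$. This forces $e$ and $e'$ to be linearly independent, and [C] fails.

\medskip
\noindent{\bf Step 3: necessity of [C].} Let $Y_+,Y_-$ be disjoint nonempty closed sets, invariant under $\R e_+$ and $\R e_-$, where $e_\pm$ are independent unit vectors. By compactness, there is $\eta>0$ such that an element of $Y_+$ and an element of $Y_-$ never coincide in $B_{1/\eta}$ after translations of length at most $\eta$. Let $A_\pm$ be the set of $y$ such that $\Lambda-y$ coincides in $B_{\eta+1/\eta}$ with an element of $Y_\pm$. These sets satisfy condition (a) of Proposition~\ref{pro:barrier} in the appendix.

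By [S0] and \eqref{scale}, there is $C$ such that, for all $r\geq1$ and all $y$, every ball of radius $Cr$ contains a point $y'\sim_ry$. (This is the usual linear repetitivity of self-similar patterns \cite{Sol}.) Fix $\omega_\pm\in Y_\pm$, let $L\geq1$, and put $r=L+\eta+1/\eta$. Every ball of radius $Cr$ then contains a point $y$ such that $\Lambda-y$ coincides with $\omega_\pm$ in $B_r$. By the invariance of $Y_\pm$, the segment $y+[-L,L]e_\pm$ lies in $A_\pm$. This is condition (b), and Proposition~\ref{pro:barrier} gives a local Hamiltonian which does not homogenize. \hfill$\Box$

\section{The Penrose tiling: a counterexample}\label{sec:penrose}

Let $\F\subset\R$ be a real quadratic field, with conjugation $x\mapsto x^*$. The star acts entrywise on vectors, matrices and linear forms. Let $\Gamma\subset\F^N$ be a free abelian group of rank $2N$, and let $W\subset\R^N$ be a compact convex polytope with nonempty interior. We consider any set $\Lambda$ with
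\begin{equation}\label{quad}
\{\gamma\in\Gamma:\gamma^*\in\operatorname{int}W\}\subset\Lambda\subset\{\gamma\in\Gamma:\gamma^*\in W\},
\end{equation}
under the following assumption.
\begin{itemize}
\item[{[Q]}] Two facets of $W$ lie in hyperplanes $\{\ell_i^*=c_i\}$, $i=1,2$, where $c_i\in\R$ and $\ell_1,\ell_2$ are independent linear forms with coefficients in $\F$.
\end{itemize}

\begin{theo}\label{thm:quad}
Assume {\rm[Q]}, and let $\Lambda$ be as in \eqref{quad} or an invertible affine image of such a set. There are a Lipschitz coercive function $H_0$, a smooth bounded local function $V$ and $\nu_0>0$ with the following property. For every $\nu\in[0,\nu_0]$, the solutions of
\begin{equation}\label{cex}
u_t^\e-\e\nu\Delta u^\e+H_0(Du^\e)=V\Big(\frac x\e\Big)\quad\hbox{in }\R^N\times(0,\infty),\qquad u^\e(\cdot,0)=0,
\end{equation}
do not converge locally uniformly as $\e\to0$. Moreover, no subsequence converges locally uniformly to a function independent of $x$.
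\end{theo}

The solution of \eqref{HJbar} with $u_0=0$ is $-t\bar H(0)$. The last assertion therefore rules out homogenization along any subsequence.

\medskip
\noindent{\bf Proof.} We construct sets $A_\pm$ satisfying conditions (a) and (b) of Proposition~\ref{pro:barrier}. These conditions are preserved by invertible affine maps, so we assume \eqref{quad}. Let $\mathcal O$ be the ring of integers of $\F$, and put $\Gamma_i=\ell_i(\Gamma)$. The group $\Gamma$ is commensurable with $\mathcal O^N$, and $\Gamma_i$ is commensurable with $\mathcal O$. We use two consequences.
\begin{itemize}
\item[(L1)] The set $\{(\gamma,\gamma^*):\gamma\in\Gamma\}$ is a lattice of $\R^N\times\R^N$ with dense second projection. So for every $\rho>0$ there is $R(\rho)$ such that this lattice meets every product of a ball of radius $R(\rho)$ and a ball of radius $\rho$. The same holds for $\Gamma\cap\ker\ell_i$ inside $\ker\ell_i\times\ker\ell_i^*$.
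\item[(L2)] There is $c_0>0$ such that $|zz^*|\geq c_0$ for all nonzero $z\in\Gamma_i$. The lattices $\{(z/L,Lz^*):z\in\Gamma_i\}$, $L>0$, thus have a fixed covolume and no short vectors. Hence there is $C_0$ such that every rectangle of area $C_0$ with sides parallel to the axes contains a point $(z,z^*)$ with $z\in\Gamma_i$.
\end{itemize}

\medskip
\noindent{\bf Step 1: new coordinates.} Choose an integer $a\geq1$ with $a\Gamma_1\subset\Gamma_2$. The numbers $\tau\in\F$ with $\tau\Gamma_2\subset\Gamma_1$ include a nonzero multiple of $\mathcal O$, so their conjugates are dense in $\R$. Choose one with $-1/a<\tau^*<0$. The matrix
$$S:=\begin{pmatrix}1&0\\a&1\end{pmatrix}\begin{pmatrix}1&\tau\\0&1\end{pmatrix}=\begin{pmatrix}1&\tau\\a&1+a\tau\end{pmatrix}$$
is an automorphism of $\Gamma_1\times\Gamma_2$. Write $\ell=(\ell_1,\ell_2)$ and $c=(c_1,c_2)$, and put $m=(m_1,m_2):=S^{-1}\ell$. The forms $m_1,m_2$ are independent, and $m(\Gamma)\subset\Gamma_1\times\Gamma_2$.

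Let $\kappa=(S^*)^{-1}c$, and set $s_i(z):=z^*-\kappa_i$ for $z\in\Gamma_i$. For $z=(z_1,z_2)\in\Gamma_1\times\Gamma_2$ define
$$t(z):=(Sz)^*-c=s_1(z_1)\begin{pmatrix}1\\a\end{pmatrix}+s_2(z_2)\begin{pmatrix}\tau^*\\1+a\tau^*\end{pmatrix}.$$
The entries of the first column have the same sign, and those of the second have opposite signs. Hence there is $\theta>0$ such that
\begin{equation}\label{signs}
\begin{aligned}
|s_2(z_2)|<\theta|s_1(z_1)|&\quad\Longrightarrow\quad t_1(z)\,t_2(z)>0,\\
|s_1(z_1)|<\theta|s_2(z_2)|&\quad\Longrightarrow\quad t_1(z)\,t_2(z)<0.
\end{aligned}
\end{equation}

Let $\rho>0$ be a small number, to be fixed in Step 3. Define $A_+$ as the set of $y\in\R^N$ such that $m_2(y)\in\Gamma_2$, $|s_2(m_2(y))|\leq\rho$, and
$$|s_2(m_2(y))|<\theta|s_1(z)|\qquad\hbox{for all }z\in\Gamma_1\hbox{ with }|z-m_1(y)|\leq1.$$
Define $A_-$ by exchanging the indices $1$ and $2$.

\medskip
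\noindent{\bf Step 2: the sets $A_\pm$ contain large discs.} Let $y_0\in\R^N$ and $L\geq1$, and let $\sigma\in(0,\rho]$ be a small constant. By (L2) there is $z_2\in\Gamma_2$ with
$$|s_2(z_2)|\leq\sigma/L,\qquad|z_2-m_2(y_0)|\leq C_0L/\sigma.$$
Again by (L2), distinct elements $z\in\Gamma_1$ with $\theta|s_1(z)|\leq\sigma/L$ are at least $c_0\theta L/(2\sigma)$ apart. If $\sigma$ is small enough, independently of $L$ and $y_0$, there is thus a closed interval of length $2|m_1|L+2$ which contains none of them and lies within $O(L)$ of $m_1(y_0)$.

Choose $\bar y$ with $|\bar y-y_0|=O(L)$ such that $m_1(\bar y)$ is the midpoint of this interval and $m_2(\bar y)=z_2$. Then $\{m_2=z_2\}\cap\overline B_L(\bar y)\subset A_+$. The same argument applies to $A_-$. This proves (b), with $n_+$ and $n_-$ the unit normals to $\ker m_2$ and $\ker m_1$.

\medskip
\noindent{\bf Step 3: a bounded patch tells $A_+$ from $A_-$.} We choose $\rho$ small, and then $\eta$ small depending on $\rho$. In this step the constants in $O(\cdot)$ depend on neither. Suppose that (a) fails for $\eta$. Then there are $y\in A_+$, $y'\in A_-$ and $\gamma=y'-y+O(\eta)$ such that
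\begin{equation}\label{agree}
x\in\Lambda\iff x+\gamma\in\Lambda\qquad\hbox{for }|x-y|<1/\eta-\eta.
\end{equation}
This ball meets $\Lambda$, so $\gamma\in\Gamma$.

We have $|\gamma^*|\leq\rho$. Otherwise, let $w\in W$ maximize $w\cdot\gamma^*$. By convexity, $\operatorname{int}W\cap B_{\rho/2}(w)$ contains a ball of radius comparable to $\rho$, and the translate of this ball by $\gamma^*$ misses $W$. By (L1), this contradicts \eqref{agree} when $\eta$ is small.

Now consider the two elements of $\Gamma_1\times\Gamma_2$
$$z:=\big(m_1(y')-m_1(\gamma),\ m_2(y)\big),\qquad z':=z+m(\gamma)=\big(m_1(y'),\ m_2(y)+m_2(\gamma)\big).$$
We have $z=m(y)+O(\eta)$ and $z'=m(y')+O(\eta)$. The definition of $A_\pm$ and \eqref{signs} give
$$t_1(z)\,t_2(z)>0>t_1(z')\,t_2(z').$$
So there is $i\in\{1,2\}$ such that $t_i(z)$ and $t_i(z')=t_i(z)+\ell_i^*(\gamma^*)$ are nonzero and have opposite signs. Moreover $|s_2(z_2)|\leq\rho$ and $s_1(z_1)=s_1(z_1')-m_1^*(\gamma^*)=O(\rho)$. Hence $t(z)=O(\rho)$.

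Let $w_i$ be a fixed point in the relative interior of the $i$-th facet in [Q], and let $h=(Sz)_i\in\Gamma_i$. The hyperplane $\{\ell_i=h\}$ passes within $O(\eta)$ of $y$. Since $h^*=c_i+t_i(z)$, the hyperplane $\{\ell_i^*=h^*\}$ passes within $O(\rho)$ of $w_i$. The elements $x\in\Gamma$ with $\ell_i(x)=h$ form a coset of $\Gamma\cap\ker\ell_i$. By (L1), one of them satisfies
$$|x-y|\leq R(\rho)+1,\qquad|x^*-w_i|=O(\rho).$$
The points $x^*$ and $x^*+\gamma^*$ are both within $O(\rho)$ of $w_i$, and they lie strictly on opposite sides of $\{\ell_i^*=c_i\}$. Near $w_i$, the polytope $W$ is a half-space bounded by this hyperplane. For $\rho$ small, exactly one of $x$ and $x+\gamma$ therefore belongs to $\Lambda$. For $\eta$ small this contradicts \eqref{agree}, and (a) is proved. \hfill$\Box$

\begin{cor}\label{cor:penrose}
The conclusion of Theorem~\ref{thm:quad} holds for every Penrose rhombus tiling. In particular, no Penrose tiling has the homogenization property.
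\end{cor}

\noindent{\bf Proof.} We use de Bruijn's description \cite{dB}; see also \cite[Chapter 7]{BG}. Let $\zeta=e^{2\pi i/5}$. After a similarity, the edges are translates of the vectors $\zeta^j$, and the vertices have the form $\sum_{j=0}^4k_j\zeta^j$ with $k_j\in\Z$ and {\it index} $\sum k_j\in\{1,2,3,4\}$. The vertices of index $1$ are the points of $1+(1-\zeta)\Z[\zeta]$ whose image under $\zeta\mapsto\zeta^2$ lies in a translate of the pentagon with vertices $\zeta^j$, up to a choice on its boundary.

Take $\F=\Q(\sqrt5)$. The automorphism $\zeta\mapsto\zeta^2$ sends $x_1+x_2\zeta$ to $x_1^*+x_2^*\zeta^2$ for $x_1,x_2\in\F$. In the bases $(1,\zeta)$ and $(1,\zeta^2)$, the vertices of index $1$ thus form a translate of a set \eqref{quad}. The sides of the pentagon are parallel to elements of $\Q(\zeta)$, so [Q] holds.

The index increases by one along each edge $\zeta^j$, and all four indices occur in every large ball. So the index of a vertex can be read from a bounded patch of the tiling. A function which is local for the vertices of index $1$ is therefore local for the tiling. \hfill$\Box$

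\begin{rem}\rm
Theorem~\ref{thm:quad} applies directly to the vertices of the Ammann--Beenker tiling, where $\F=\Q(\sqrt2)$ and $W$ is an octagon. It also applies to the icosahedral rhombohedral tiling of $\R^3$, where $\F=\Q(\sqrt5)$ and $W$ is a triacontahedron. See \cite[Chapter 7]{BG} for these descriptions.
\end{rem}

\begin{rem}\rm
We do not know whether homogenization can fail for a canonical tiling of codimension one which violates [D]. Our results also leave open the case of generic cut-and-project sets of codimension two or more.
\end{rem}

\section{Appendix: barriers along flat obstacles}

Let $n_+,n_-$ be linearly independent unit vectors. A {\it disc orthogonal to $n_\pm$} is a closed ball of an affine hyperplane with this normal. Choose $f_\pm\in\R^N$ with $f_\pm\cdot n_\pm=1$ and $f_\pm\cdot n_\mp=0$, and set
$$H_0(p):=\max\big\{2|p\cdot f_-|-2|p\cdot f_+|,\ |p|-3\big\}.$$
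This function is coercive and Lipschitz, with constant $M\geq1$ say, and
\begin{equation}\label{saddle}
H_0(sn_\pm)=\mp2|s|\qquad\hbox{for }|s|\leq1.
\end{equation}
The next proposition adapts the mechanism of \cite{Zi,FS,FFZ} to patterns.

\begin{pro}\label{pro:barrier}
Let $\Lambda$ be a pattern. Suppose that there are sets $A_\pm\subset\R^N$ and constants $\eta,C>0$ such that:
\begin{itemize}
\item[(a)] $y\not\sim_{1/\eta}y'$ whenever $\dist(y,A_+)<\eta$ and $\dist(y',A_-)<\eta$;
\item[(b)] for each sign and each $L\geq1$, every ball of radius $CL$ contains a disc of radius $L$ which is orthogonal to $n_\pm$ and contained in $A_\pm$.
\end{itemize}
Then there are a local function $V$, bounded together with all its derivatives, and $\nu_0>0$ for which the conclusion of Theorem~\ref{thm:quad} holds.
\end{pro}

\noindent{\bf Proof.}

\noindent{\bf Step 1: the potential.} Put $V_0(y)=1$ if $y\sim_{1/\eta}y'$ for some $y'$ with $\dist(y',A_+)<\eta$, and $V_0(y)=-1$ otherwise. Let $V$ be the convolution of $V_0$ with a smooth probability density supported in $B_{\eta/2}$. Then $V$ is local and $|V|\leq1$. By (a), $V=\pm1$ within distance $\eta/2$ of $A_\pm$. Since $H_0(0)=0$, the solution of \eqref{cex} satisfies $|u^\e|\leq t$.

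\medskip
\noindent{\bf Step 2: the barriers.} Let $h$ be smooth, even and convex, with $h(0)=0$ and $|h'|=1$ outside $(-\eta/2,\eta/2)$. Put $\nu_0=1/(4\|h''\|_\infty)$. Fix $s>0$ and a smooth nondecreasing function $\chi$ which vanishes on $(-\infty,s]$ and satisfies $\chi(2s)\geq2s$.

For $\e\leq2s$, condition (b) shows that every ball of radius $2Cs$ contains a disc $D\subset\e A_+$ of radius $2s$, orthogonal to $n_+$. Let $x_0$ be its centre. On $\overline B_{2s}(x_0)\times[0,s/(2M)]$ consider the smooth function
$$\psi(x,t):=\frac t2-\e\,h\Big(\frac{n_+\cdot(x-x_0)}\e\Big)-\chi\big(|x-x_0|+Mt\big).$$
The time derivative of the last term absorbs its contribution to $H_0(D\psi)$. Hence
$$\psi_t-\e\nu\Delta\psi+H_0(D\psi)-V\Big(\frac x\e\Big)\leq\frac12+\nu h''+H_0(-h'n_+)-V\Big(\frac x\e\Big)+O(\e),$$
where $O(\e)$ depends on $s$ but not on $x_0$.

Where $|n_+\cdot(x-x_0)|<\e\eta/2$, we have $V(x/\e)=1$ and, by \eqref{saddle}, $H_0(-h'n_+)\leq0$. Elsewhere $H_0(-h'n_+)=-2$ and $V\geq-1$. In both cases the right-hand side is at most $-1/4+O(\e)$. So $\psi$ is a strict subsolution for small $\e$.

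We also have $\psi\leq0$ at $t=0$, and $\psi\leq t/2-2s\leq-t$ for $|x-x_0|=2s$. Thus $u^\e\geq\psi$. In particular $u^\e\geq t/2$ on $D\cap\overline B_{s/2}(x_0)$ for $t\leq s/(2M)$. For a disc in $\e A_-$, the function $-\psi$ with $n_-$ in place of $n_+$ is a strict supersolution, and gives $u^\e\leq-t/2$ in the same way.

\medskip
\noindent{\bf Step 3: the limits.} Let $u$ be a locally uniform limit of a subsequence of $u^\e$. By Step 2 and compactness, for every $s>0$, every closed ball of radius $2Cs$ contains discs $D_\pm$ of radius $s/2$, orthogonal to $n_\pm$, such that
\begin{equation}\label{both}
\pm u(x,t)\geq t/2\qquad\hbox{for }x\in D_\pm,\ \ 0\leq t\leq s/(2M).
\end{equation}
So $u$ is not independent of $x$.

Suppose finally that the whole family converges to $u$. Since $u^\e(x,t)=\e u^1(x/\e,t/\e)$, the function $u$ is positively homogeneous of degree one. Take $s=1$ and a ball disjoint from the hyperplane $\{n_+\cdot x=0\}$. For the corresponding disc $D_+$, the set $\bigcup_{1\leq\kappa\leq2}\kappa D_+$ has nonempty interior. By homogeneity, $u\geq t/2$ on this set for $t\leq1/(2M)$. But for small $s$ the same set contains a disc $D_-$ satisfying \eqref{both}, a contradiction. \hfill$\Box$

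\end{document}
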